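\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,enumitem,mathptmx}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\LL}{\mathscr L}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Lmot}{\mathrm L_{mot}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\iMap}{\underline{\Map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cof}{\mathrm{cof}}
\renewcommand{\setminus}{\smallsetminus}
\setlist[enumerate]{noitemsep,topsep=1pt}

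\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\begin{document}
\title{{\bf On the algebraic Oka principle for spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of polynomial maps between any two complex affine spheres is weakly equivalent to the space of continuous maps. This settles the version in families of Wood's problem on polynomial representatives of homotopy classes. We also extend the theorem of Garland--Raghunathan and Quillen on algebraic loop groups, for special linear and symplectic groups, to spheres of all dimensions. The proof compares iterated Tate loop spaces of motivic spheres with their topological counterparts. It yields along the way an unstable periodicity $\Omega^{1,0}S^{2n+1,n}\simeq\Omega^{1,1}S^{2n+1,n+1}$ over the complex numbers for every $n\geq 1$.
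\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
A classical theorem of Garland--Raghunathan \cite{GR} and Quillen \cite{Mitchell} asserts that the group $SL_r(\C[t,t^{-1}])$ has the homotopy type of the space of all continuous loops in $SU(r)$. For $r=2$, this is a statement about maps between spheres. Write $Q_n$ for the complex affine quadric $z_0^2+\cdots+z_n^2=1$, which deformation retracts onto $S^n$. Then $Q_1\cong\Gm$ and $Q_3\cong SL_2$, so polynomial maps $Q_1\to Q_3$ account for the entire homotopy type of $\Map(S^1,S^3)$.

In this work, we ask whether the same holds for every pair of spheres. At the level of path components, this question goes back to Wood. Having shown that real polynomial maps between spheres are frequently constant \cite{Wood68}, he raised the problem of representing elements of $\pi_n(S^m)$ by polynomial maps $Q_n\to Q_m$ \cite{Wood93}; see \cite{Turiel,FH} for explicit constructions. Asok, Bachmann and Hopkins recently showed that every element has such a representative, and that the representative is in most cases unique up to algebraic homotopy \cite[Theorem 3]{ABHSurvey}. Those results concern individual maps. An Oka principle in the full sense asks that families of continuous maps can be made polynomial as well.

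For complex affine varieties $X$ and $Y\subset\A^N$, let $\Pol(X,Y)\subset\mathscr O(X)^N$ be the set of morphisms $X\to Y$. Morphisms of bounded degree form an affine variety, which we give its analytic topology, and we give $\Pol(X,Y)$ the topology of the union.

\begin{thmintro}[See Theorem~\ref{thm:spheres}]
\label{thmintro:spheres}
For all integers $m,n\geq1$, the map
\[
\Pol(Q_n,Q_m)\longrightarrow\Map(Q_n(\C),Q_m(\C))\simeq\Map(S^n,S^m)
\]
is a weak homotopy equivalence.
\end{thmintro}

Thus any family of continuous maps parameterized by a finite complex can be deformed to a continuous family of polynomial maps of bounded degree. Moreover, the deformation can be kept fixed on a subcomplex where the family is already of that kind. We know of no earlier proof of this for any pair $m,n\geq2$. In the body of the text we allow further sources and targets (Theorem~\ref{thm:oka}). In particular, we obtain higher-dimensional versions of the theorem on loop groups.

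\begin{thmintro}[See Corollary~\ref{cor:groups}]
For all $n,r\geq1$, there are weak equivalences
\[
SL_r(\mathscr O(Q_n))\simeq\Map(S^n,SU(r))\qquad\text{and}\qquad Sp_{2r}(\mathscr O(Q_n))\simeq\Map(S^n,Sp(r)).
\]
\end{thmintro}

The spaces $\Pol(Q_n,Y)$ are unions of varieties whose singularities we cannot control. Nevertheless, they are the complex realizations of mapping spaces in motivic homotopy theory, where $Q_n$ is a sphere. The theorems therefore amount to the assertion that complex realization commutes with certain iterated $\Gm$-loop spaces, which is false for general targets. We establish the required comparison in Theorem~\ref{thm:comparison}.

The proof is an induction on the stem, descending from the stable range. Simplicial suspensions can be undone by a classical desuspension tower, whose layers are built from spheres in lower stems. To undo a suspension by $\Gm$, we trade it for a simplicial one by means of the following result. Its case $n=1$ is due to Asok, Bachmann and Hopkins \cite[Theorem 6.7]{ABHWhitehead}.

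\begin{thmintro}[See Theorem~\ref{thm:periodicity}]
\label{thmintro:periodicity}
For every $n\geq1$, there is an equivalence of motivic spaces over $\C$
\[
\Omega^{1,0}S^{2n+1,n}\simeq\Omega^{1,1}S^{2n+1,n+1}.
\]
\end{thmintro}

When $n=1$, a map between these spaces is supplied by the group structure on $SL_2$. In general we build the map one cell at a time. The obstructions lie in just those degrees in which the comparison is already known, so the two results can be proved by a single induction.

\subsubsection*{Notation, conventions and relation to other work}
We work over $\C$. Write $\Sm$ for the category of smooth varieties, $\Spc$ for the $\infty$-category of motivic spaces, and $\Lmot$ for motivic localization of presheaves of spaces on $\Sm$. The $S^1$-stable and $\PP^1$-stable categories are $\SH^{S^1}$ and $\SH$. We set $S^{a,b}=S^{a-b}\wedge\Gm^{\wedge b}$ and $\Omega^{a,b}=\iMap_*(S^{a,b},-)$, and we abbreviate $\Omega=\Omega^{1,0}$. There are equivalences $Q_{2n-1}\simeq\A^n\setminus0\simeq S^{2n-1,n}$ and $Q_{2n}\simeq S^{2n,n}$ \cite{ADF}. A pointed space is \emph{$m$-connective} if its homotopy sheaves $\bpi_i$ are trivial for $i<m$. We write $\mathbf M_{-w}$ for the $w$-fold contraction of a sheaf $\mathbf M$, and $M(-)$ for the (reduced) motive of a pointed space or $S^1$-spectrum.

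The solution of Wood's problem outlined in \cite{ABHSurvey} compares motivic and classical homotopy by unstable Adams--Novikov methods. It relies on the proof of the Wilson space hypothesis by Bachmann and Hopkins. Theorem~\ref{thm:comparison} is a comparison of a similar kind, but its proof uses neither that hypothesis nor the results of \cite{ABHSurvey}. In the stable range, motivic and classical homotopy groups of spheres were compared by Gant and Williams \cite{GW}. Affine Grassmannians were used to compute the motive of $\Omega^{1,1}S^{2n+1,n+1}$ by Bachmann and Hopkins \cite{BH}. We include a proof of that computation because we also need an $S^1$-stable cell structure. The idea of studying analytic spaces of morphisms through rigidity and resolution of singularities comes from the semi-topological theories of Friedlander and Walker \cite{FW}.

\section{Complex realization and rigidity}
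We use the following results of Morel throughout. See \cite[Theorems 6.13, 6.38 and 6.53, Corollary 6.43]{MField} and \cite[Theorem 2.3.3]{AWW}.

\begin{theorem}[Morel]
\label{thm:morel}
The following statements hold.
\begin{enumerate}
\item The functor $\Lmot$ preserves connectivity, and it preserves fiber sequences with simply connected base.
\item If $\X\in\Spc_*$ is connected, then so is $\Omega^{w,w}\X$, and $\bpi_i\Omega^{w,w}\X=(\bpi_i\X)_{-w}$.
\item For $q,w\geq1$, the group of maps $\Gm^{\wedge w}\to\Sigma^i\Gm^{\wedge q}$ in $\SH^{S^1}$ is $K^{MW}_{q-w}(\C)$ if $i=0$, and vanishes if $i>0$.
\end{enumerate}
\end{theorem}

Complex realization $\re$ is the colimit-preserving extension of $U\mapsto U(\C)$ to presheaves on $\Sm$. It preserves finite products. It inverts motivic equivalences, and also all maps that are equivalences on \'etale stalks \cite[\S5]{DI}. Realizing the evaluation map gives a natural comparison map
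\[
\re\iMap(\X,\Y)\longrightarrow\Map(\re\X,\re\Y),
\]
and similarly for pointed mapping spaces.

\subsubsection*{Realization of fiber sequences}
\begin{defn}
A presheaf of sets $\mathbf M$ on $\Sm$ is \emph{rigid} if $\mathbf M(\C)\to\mathbf M(\mathscr O^h_{U,u})$ is bijective for every $U\in\Sm$ and every closed point $u\in U$. Equivalently, the \'etale sheafification of $\mathbf M$ is constant.
\end{defn}

Restriction to $u$ is a natural retraction of the map in the definition. It follows that if $\mathbf M'\to\mathbf M\to\mathbf M''$ is an exact sequence of Nisnevich sheaves of groups with rigid outer terms, then $\mathbf M$ is rigid.

\begin{lem}
\label{lem:fibers}
Let $\X$ be a pointed motivic space.
\begin{enumerate}
\item If $\bpi_0\X$ is rigid, then $\re$ preserves fiber sequences with base $\X$.
\item If $\bpi_i\X$ is rigid for $i<s$, then $\re\Omega^s\X\simeq\Omega^s\re\X$.
\item If $\X$ is $m$-connective, then so is $\re\X$.
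\item If $\X$ is connected and every $\bpi_i\X$ is rigid, then $\X(\C)\to\re\X$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathscr F\to\mathscr E\to\X$ be a fiber sequence. Passing to \'etale hypersheaves preserves this sequence and does not change its realization. The component of the base-point of $\X$ then becomes a summand. Since $\re$ preserves coproducts, we may assume that $\X$ is connected. In that case, the map $\mathscr E\to\X$ is the map of bar constructions $\mathscr F_{hG}\to\ast_{hG}$ for $G=\Omega\X$. As $\re$ preserves colimits and finite products, its realization is $(\re\mathscr F)_{h\re G}\to B\re G$, whose fiber is $\re\mathscr F$. This proves (1). Point (2) follows by induction on $s$, and (3) follows by induction from $\re\X\simeq B\re\Omega\X$. In the situation of (4), the map to $\X$ from the constant presheaf with value $\X(\C)$ induces isomorphisms on \'etale homotopy sheaves.
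\end{proof}

\begin{lem}
\label{lem:rigidity}
Let $\mathbf M$ be a strictly $\A^1$-invariant sheaf and let $w\geq2$. If $\mathbf M_{-w}\otimes\Q$ is rigid, then so is $\mathbf M_{-w}$.
\end{lem}

\begin{proof}
A twofold contraction of a strictly $\A^1$-invariant sheaf has framed transfers (\cite[Theorem 5.19]{BY}; see also \cite[\S6.2]{Feld}). For a prime $\ell$, the presheaf kernel and cokernel of multiplication by $\ell$ on $\mathbf M_{-w}$ are therefore homotopy invariant stable framed presheaves killed by $\ell$. Such presheaves are rigid by the rigidity theorem of Ananyevskiy and Druzhinin \cite{AD}. Hence the complement of the summand $\mathbf M_{-w}(\C)$ in $\mathbf M_{-w}(\mathscr O^h_{U,u})$ is uniquely divisible. It is torsion by hypothesis, so it vanishes.
\end{proof}

\begin{ex}
\label{ex:EM}
For $m\geq q\geq0$, the motivic Eilenberg--Mac Lane space $K(\Z(q),m)$ is $(m-q)$-connective. Its realization is $K(\Z,m)$, and the fundamental class $S^{m,q}\to K(\Z(q),m)$ realizes to a generator. This is a consequence of the motivic Dold--Thom theorem when $m=2q$ \cite[\S3]{VMEM}, and the other cases follow from Lemma~\ref{lem:fibers}(2). The space $\Omega^{w,w}K(\Z(q),m)$ is $K(\Z(q-w),m-w)$ if $w\leq q$, and is contractible if $w>q$.

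For $n\geq2$, the fundamental class $S^{2n-1,n}\to K(\Z(n),2n-1)$ induces isomorphisms on rationalized homotopy sheaves \cite[\S5.2]{AFH}. In particular, $\Omega^{w,w}S^{2n-1,n}$ has torsion homotopy sheaves when $w>n$.
\end{ex}

\subsubsection*{Realization of singular varieties}
\begin{lem}
\label{lem:singular}
Let $Z$ be a separated scheme of finite type over $\C$, and let $h_Z$ be the presheaf that it defines on $\Sm$. The natural map $\re h_Z\to Z(\C)$ is an equivalence.
\end{lem}

\begin{proof}
Define $\re$ in the same way on presheaves on all separated schemes of finite type. On complex points, Nisnevich squares and abstract blow-up squares are homotopy pushouts. Hence $\re$ inverts cdh-local equivalences. Because the cdh topology comes from a bounded cd-structure \cite[\S2]{Vcdh}, these are the maps that induce isomorphisms on cdh homotopy sheaves.

Let $E$ be the left Kan extension of $h_Z$ to all such schemes, so that $\re E=\re h_Z$. The counit $E\to Z$ is an equivalence on sections over smooth schemes. By resolution of singularities, every scheme has a cdh cover by smooth schemes. Thus $E\to Z$ is a cdh-local equivalence.
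\end{proof}

\section{Cellular spectra and Tate loop spaces}
In this section, we show that motives detect the connectivity of certain maps. We then check that this applies to maps into $\Omega^{1,1}S^{2n+1,n+1}$.

\subsubsection*{A Hurewicz theorem}
Let $\mathcal C\subset\SH^{S^1}$ be the smallest full subcategory that contains $\Gm^{\wedge q}$ for $q\geq1$ and is closed under colimits and extensions. It is closed under smash products. We call a pointed motivic space \emph{stably cellular} if its $S^1$-suspension spectrum lies in $\mathcal C$.

\begin{lem}
\label{lem:hurewicz}
If $E\in\mathcal C$ and $M(E)$ is a sum of motives $\Z(q)[2q]$ with $q\geq m$, then $E$ is $m$-connective.
\end{lem}

\begin{proof}
For $w\geq1$, set $\pi_s^wE=[\Sigma^s\Gm^{\wedge w},E]$ and $H_s^wE=\operatorname{Hom}(\Z(w)[w+s],M(E))$. The motivic cohomology group $H^i(\C,\Z(j))$ vanishes for $i>j$, so $H^w_sE=0$ for $s<m$.

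Suppose that $\pi^w_sE=0$ for all $s<r$ and all $w\geq1$; this holds for $r=0$. Attaching cells, we obtain a map $E'\to E$ that is an isomorphism on every $\pi_s^w$, where $E'$ is built from cells $\Sigma^s\Gm^{\wedge q}$ with $s\geq r$ and $q\geq1$, in order of increasing $s$. This map is an equivalence because $E\in\mathcal C$. In particular, $E$ is $r$-connective. It remains to show that $\pi^w_rE=0$ if $r<m$.

Let $\Sigma^rP_1\to\Sigma^rP_0$ be the first attaching map, where the $P_i$ are sums of spectra $\Gm^{\wedge q}$. By Theorem~\ref{thm:morel}(3), $\pi^w_rE$ is the cokernel of $\pi_0^wP_1\to\pi^w_0P_0$. Likewise, $H^w_rE$ is the cokernel of $H_0^wP_1\to H^w_0P_0$. For a single cell, the Hurewicz map is $K^{MW}_{q-w}(\C)\to K^M_{q-w}(\C)$. Since the fundamental ideal of $W(\C)$ vanishes, this is an isomorphism for $w\leq q$. For $w>q$, its target is zero and its source is generated by $\eta^{w-q}$. Hence $\pi_0^wP_i\to H_0^wP_i$ is onto, and its kernel is zero for $w=1$ and lies in $\eta\cdot\pi_0^{w-1}P_i$ for $w\geq2$. The vanishing of $H^w_rE$ now gives $\pi_r^1E=0$ and $\pi_r^wE=\eta\cdot\pi_r^{w-1}E$ for $w\geq2$. We conclude by induction on $w$.
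\end{proof}

\begin{cor}
\label{cor:whitehead}
Let $f$ be a map of simply connected, stably cellular motivic spaces. If $M(\cof(f))$ is a sum of motives $\Z(q)[2q]$ with $q\geq m\geq1$, then $\fib(f)$ is $(m-1)$-connective.
\end{cor}

\begin{proof}
The fiber of $\Sigma^\infty_{S^1}f$ is $(m-1)$-connective by Lemma~\ref{lem:hurewicz}. For a map of nilpotent motivic spaces, this is equivalent to the assertion by the Whitehead theorem \cite[Theorem 5.2]{ABHWhitehead}.
\end{proof}

\subsubsection*{Tate loops on punctured affine space}
Call a motive \emph{pure Tate} if it is a sum of motives $\Z(q)[2q]$, with finitely many summands for each $q$. The group of maps $\Z(q)[2q]\to\Z(q')[2q']$ is $\Z$ for $q=q'$ and zero otherwise. Thus, maps of pure Tate motives correspond bijectively to maps of their graded singular homology groups. There are no non-zero maps $\Z(q)[2q]\to\Z(q')[2q'+1]$, so extensions of pure Tate motives split.

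\begin{proposition}
\label{prop:tateloops}
For $n\geq1$, set $\LL_n=\Omega^{1,1}S^{2n+1,n+1}$.
\begin{enumerate}
\item The space $\LL_n$ is stably cellular.
\item The comparison map $\re\LL_n\to\Omega S^{2n+1}$ is an equivalence.
\item There is an equivalence $M(\LL_n)\simeq\bigoplus_{j\geq1}\Z(nj)[2nj]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $G_r=\Omega^{1,1}SL_r$, which is a connected group in $\Spc$. Apply $\Omega^{1,1}$ to the fiber sequence $\A^{n+1}\setminus0\to BSL_n\to BSL_{n+1}$. By Theorem~\ref{thm:morel}(2), this identifies $\LL_n$ with the fiber of $BG_n\to BG_{n+1}$, i.e., with the bar construction $(G_{n+1})_{hG_n}$.

By a theorem of Bachmann \cite[Theorem 15]{Bachmann}, $G_r$ is equivalent to the affine Grassmannian of $SL_r$. Let $F_q$ be the union of the Schubert cells of dimension $\leq q$. It is projective, $F_0$ is a point, and $F_q\setminus F_{q-1}$ is a disjoint union of $e_q$ copies of $\A^q$, where $\sum_qe_qt^q=\prod_{i=1}^{r-1}(1-t^i)^{-1}$. The $S^1$-stable homotopy types of singular varieties may be computed in the cdh topology (\cite[Proposition 6.2]{ABHWhitehead}, based on \cite[Theorem 4.2]{Vcdh}). In that topology, the quotient of a projective variety by a closed subvariety depends only on the open complement, since any two compactifications are dominated by a third. Hence $F_q/F_{q-1}$ is $S^1$-stably a sum of $e_q$ copies of $\PP^q/\PP^{q-1}\simeq S^{2q,q}$. So $G_r$ is stably cellular and its motive is pure Tate. Point (1) follows from the bar construction.

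By Bott \cite{Bott}, $H_*(\Omega SU(r))$ is a polynomial ring $\Z[b_1,\dots,b_{r-1}]$, compatibly in $r$, where the classes $b_i$ of degree $2i$ come from a map $\C\PP^{r-1}\to\Omega SU(r)$. This map factors through $\re G_r$. Indeed, $\C\PP^{r-1}$ is homotopy equivalent to the variety of idempotent matrices $e$ of rank one, and the map sends $e$ to the loop $(te+1-e)(te_0+1-e_0)^{-1}$, where $e_0$ is the base-point. The ring map $H_*(\re G_r)\to H_*(\Omega SU(r))$ is therefore onto. Both sides are free of rank $e_q$ in degree $2q$ and vanish in odd degrees, so it is an isomorphism. Since both spaces are connected $h$-spaces, $\re G_r\simeq\Omega SU(r)$. Point (2) follows on passing to bar constructions.

Finally, let $P=\bigoplus_{j\geq0}\Z(nj)[2nj]$, and let $P\to M(G_{n+1,+})$ be the map corresponding to the classes $b_n^j$. The induced map of $M(G_{n,+})$-modules $P\otimes M(G_{n,+})\to M(G_{n+1,+})$ is an isomorphism on singular homology, hence an equivalence. Therefore $M(\LL_{n,+})\simeq M(G_{n+1,+})\otimes_{M(G_{n,+})}\Z\simeq P$.
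\end{proof}

\section{Realization of iterated Tate loop spaces of spheres}
In this section, motivic spaces are pointed and connected, and their realizations are simply connected, unless they are written as Tate loop spaces. For such a space $\X$, and integers $s\in\Z$ and $w\geq0$, the comparison map induces a homomorphism
\[
\rho_{s,w}:\pi_s(\re\Omega^{w,w}\X)\longrightarrow\pi_{s+w}(\re\X).
\]
Here, homotopy groups in degrees $\leq0$ are taken to be trivial. This is consistent in degree $0$, because $\re\Omega^{w,w}\X$ is connected.

\begin{defn}
We say that $\X$ \emph{satisfies $C(s,w)$} if $\rho_{s,w}$ is injective and $\rho_{s+1,w}$ is surjective.
\end{defn}

\begin{lem}
\label{lem:permanence}
The following statements hold.
\begin{enumerate}
\item If the base and the fiber of a fiber sequence satisfy $C(s,w)$, then so does the total space.
\item Condition $C(s,w)$ passes to retracts, and holds for every $(s+w+2)$-connective space.
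\item If $\X$ is simply connected and $\re\X$ is $2$-connected, then $\Omega\X$ satisfies $C(s,w)$ if and only if $\X$ satisfies $C(s+1,w)$.
\item If $\X$ is simply connected, $w\geq2$, and $\Omega^{w,w}\X$ has torsion homotopy sheaves, then for $s\geq0$ the map $\rho_{s,w}$ is identified with the realization map $[S^{s+w,w},\X]\to\pi_{s+w}(\re\X)$.
\item For $m>q\geq1$, the space $K(\Z(q),m)$ satisfies $C(s,w)$ whenever $s-w\geq m-2q-2$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:morel}(2) and Lemma~\ref{lem:fibers}, the functors $\re$ and $\re\Omega^{w,w}$ preserve connectivity and fiber sequences of connected spaces. The maps $\rho_{*,w}$ thus form a map of long exact sequences. Point (1) follows from the two halves of the five lemma, and (2) and (3) are immediate. Point (4) follows from Lemmas~\ref{lem:rigidity} and~\ref{lem:fibers}(4).

For (5), we use Example~\ref{ex:EM}. If $w\leq q$, the comparison map is a self-map of $K(\Z,m-w)$ preserving the generator, so it is an equivalence. If $w>q$, its source is contractible and $s+w+1>m$.
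\end{proof}

For a sphere $S=S^{a,b}$, write $d(S)=a-b$ and $c(S)=a-2b$. We call $S$ \emph{allowable} if $b\geq2$, $d(S)\geq2$ and $c(S)\leq1$.

\begin{theorem}
\label{thm:comparison}
An allowable sphere $S$ satisfies $C(s,w)$ whenever $s-w\geq c(S)-2$.
\end{theorem}

Let $P(S,t)$ denote the assertion of the theorem for all $s\leq d(S)+t$. We think of $t$ as the stem. The next three propositions supply the steps of an induction on $t$.

\subsubsection*{The stable range}
Write $\mathbf 1\in\SH$ for the sphere spectrum, $f_v\mathbf 1$ for its $v$-effective cover, and $s_v\mathbf 1$ for its slices. The spectrum $f_1\mathbf 1$ is the fiber of the unit $\mathbf 1\to H\Z$. Over $\C$ the unit is a rational equivalence, so $f_v\mathbf 1$ is torsion for $v\geq1$. We use two theorems of Levine \cite{Levine}. The first says that realization induces isomorphisms $\pi_{i,0}E\cong\pi_i\re E$ for every effective torsion spectrum $E$. The second (see also \cite[Theorem 2.12]{RSO}) says that $s_q\mathbf 1$ is a sum of spectra $\Sigma^{i,q}HA$ with $i\leq2q$, for abelian groups $A$. The realization of $\Sigma^{i,q}HA$ is the classical spectrum $\Sigma^iHA$.

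\begin{lem}
\label{lem:stable}
The realization map $\pi_{i,v}f_1\mathbf 1\to\pi_i\re f_1\mathbf 1$ is injective for $i\geq2v-2$ and surjective for $i\geq2v-1$.
\end{lem}

\begin{proof}
If $v\leq1$, then $\Sigma^{0,-v}f_1\mathbf 1$ is effective, and the map is bijective for every $i$. If $v>1$, then $\pi_{i,v}f_1\mathbf 1=\pi_{i,v}f_v\mathbf 1\cong\pi_i\re f_v\mathbf 1$. The cofiber of $\re f_v\mathbf 1\to\re f_1\mathbf 1$ is an extension of the spectra $\re s_q\mathbf 1$ with $1\leq q<v$. Its homotopy groups thus vanish in degrees $>2v-2$.
\end{proof}

\begin{proposition}
\label{prop:stablerange}
If $t\geq-1$ and $N\geq t+5$, then $P(S^{2N-1,N},t)$ holds.
\end{proposition}

\begin{proof}
We must check $C(s,w)$ for $s\leq N-1+t$ and $w\leq s+3$. For $w=0$ there is nothing to prove, and for $w=1$ we use Proposition~\ref{prop:tateloops}(2). Assume $w\geq2$. Let $\mathscr F$ be the fiber of $S^{2N-1,N}\to K(\Z(N),2N-1)$. By Lemma~\ref{lem:permanence}(1) and (5), it suffices to treat $\mathscr F$. This space is simply connected and has torsion homotopy sheaves by Example~\ref{ex:EM}. By Lemma~\ref{lem:permanence}(4), the maps $\rho_{*,w}$ are then the realization maps on motivic homotopy groups.

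The $\PP^1$-suspension theorem \cite[Theorem 1]{ABHFreudenthal} implies that, for $n\geq3$, the fiber of $S^{2n-1,n}\to\Omega^{2,1}S^{2n+1,n+1}$ is $(2n-3)$-connective. Consequently, the map $\mathscr F\to\Omega^\infty\Sigma^{2N-1,N}f_1\mathbf 1$ is an isomorphism on $\bpi_j$ for $j\leq2N-4$. By the classical suspension theorem and Example~\ref{ex:EM}, the corresponding map $\re\mathscr F\to\Omega^\infty\Sigma^{2N-1}\re f_1\mathbf 1$ is an isomorphism on $\pi_j$ for $j\leq4N-4$. We have $s+1\leq2N-4$ and $s+w+1\leq4N-4$. Hence $\rho_{s,w}$ and $\rho_{s+1,w}$ are the maps of Lemma~\ref{lem:stable} in degrees $i$ and $i+1$, where $i=s+w-2N+1$ and $v=w-N$. Since $i-2v=s-w+1\geq-2$, that lemma applies.
\end{proof}

\subsubsection*{Simplicial desuspension}
The next construction is the desuspension tower of Barratt and Hopkins \cite{Hopkins}.

\begin{lem}
\label{lem:tower}
Let $S$ be a motivic sphere with $d(S)\geq2$. There is a tower $\cdots\to T_2\to T_1\to T_0=\ast$ of simply connected motivic spaces under $S$ with the following properties.
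\begin{enumerate}
\item The connectivity of the fiber of $S\to T_m$ tends to infinity with $m$.
\item The fiber of $T_m\to T_{m-1}$ is a weak product of spaces $\Omega^m\Sigma S^{\wedge k}$ with $k\geq m$, each $k$ occurring finitely often.
\end{enumerate}
\end{lem}

\begin{proof}
Set $d=d(S)$, and first let $A$ be a $d$-connective pointed topological space. The joins $A\ast\{0,\dots,m\}$ form a cosimplicial space under $A$; let $\Tot_m$ be its $m$-th partial totalization. It is the limit of the joins $A\ast I$ over the non-empty subsets $I\subset\{0,\dots,m\}$. By the higher Blakers--Massey theorem \cite[Theorem 2.3]{Goodwillie}, the map $A\to\Tot_m$ is $(1+(m+1)(d-1))$-connected.

The fiber of $\Tot_m\to\Tot_{m-1}$ is the $m$-fold loop space of the total fiber of the $m$-cube of codegeneracies \cite[X.6.3]{BK}. The space $A\ast\{0,\dots,m\}$ is a wedge of $m$ copies of $\Sigma A$, and each codegeneracy collapses one copy. The Hilton--Milnor theorem \cite{Milnor} expresses $\Omega(\Sigma A_1\vee\cdots\vee\Sigma A_m)$, naturally in the $A_i$, as a weak product of spaces $\Omega\Sigma(A_1^{\wedge k_1}\wedge\cdots\wedge A_m^{\wedge k_m})$. Passing to the total fiber retains exactly the factors with all $k_i\geq1$. The fiber of $\Tot_m\to\Tot_{m-1}$ thus has the form stated in (2). Each factor $\Omega^m\Sigma A^{\wedge k}$ is $d$-connective, so every $\Tot_m$ is simply connected.

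These constructions are natural in $A$. Apply them sectionwise to the presheaf $S^d\wedge\Gm^{\wedge b}$ defining $S$, and then apply $\Lmot$. This functor preserves finite products and filtered colimits. By Theorem~\ref{thm:morel}(1), it also preserves the fiber sequences, loop spaces and connectivity estimates above.
\end{proof}

\begin{proposition}
\label{prop:desuspension}
Assume that $P(S',t-1)$ holds for every allowable sphere $S'$. If $S$ is allowable and $c(S)\leq0$, then $P(\Sigma S,t)$ implies $P(S,t)$.
\end{proposition}

\begin{proof}
Write $c=c(S)$ and $d=d(S)$, and suppose that $s\leq d+t$ and $s-w\geq c-2$. By Lemmas~\ref{lem:tower} and~\ref{lem:permanence}(1)--(3), it suffices to show that $S'=\Sigma S^{\wedge k}$ satisfies $C(s+m,w)$ whenever $1\leq m\leq k$. Since $c\leq0$, we have $c(S')=kc+1\leq c+1$. So $S'$ is allowable, and $s+m-w\geq c(S')-2$. Moreover,
\[
s+m-d(S')\leq d+t+k-(kd+1)=t-(k-1)(d-1).
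\]
The case $k=1$ is therefore covered by $P(\Sigma S,t)$, and the cases $k\geq2$ by $P(S',t-1)$.
\end{proof}

\subsubsection*{Shifting the weight}
Fix $n\geq2$. Let $J\simeq\Omega S^{2n+1,n}$ be the James construction on $S^{2n,n}$ \cite[Theorem 2.4.2]{AWW}, with its filtration $J_1\to J_2\to\cdots$. The $j$-th power of a suspension $\Sigma A$ is obtained from the fat wedge by attaching a cone on the $j$-fold join of $A$, naturally in $A$. Taking $A=S^{2n-1,n}$, we obtain cofiber sequences
\[
S^{2nj-1,nj}\stackrel{\alpha_j}{\longrightarrow}J_{j-1}\longrightarrow J_j.
\]
The spaces $J_j$, $J$ and $\LL_n$ are simply connected and stably cellular, and their motives are pure Tate. Let $h:\re J\to\Omega S^{2n+1}\simeq\re\LL_n$ be the equivalence given by James's theorem and Proposition~\ref{prop:tateloops}(2). We call a map $f_j:J_j\to\LL_n$ \emph{standard} if $\re f_j$ is homotopic to the restriction of $h$. For example, the unit $f_1:S^{2n,n}\to\Omega^{1,1}\Sigma^{1,1}S^{2n,n}$ is standard.

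\begin{lem}
\label{lem:standard}
The following statements hold.
\begin{enumerate}
\item The fibers of $J_j\to J$ and of any standard map $f_j$ are $(n(j+1)-1)$-connective.
\item If $j\geq2$ and $S^{2n+1,n+1}$ satisfies $C(nj-1,nj+1)$, then every standard map $f_{j-1}$ extends to a standard map $f_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Both maps in (1) are isomorphisms on singular homology in degrees $\leq2nj$. Hence their cofibers have motive $\bigoplus_{i>j}\Z(ni)[2ni]$, and Corollary~\ref{cor:whitehead} applies.

For (2), set $w=nj+1$. Since $w>n+1$, Example~\ref{ex:EM} shows that Lemma~\ref{lem:permanence}(4) applies to $S^{2n+1,n+1}$. By adjunction, the hypothesis then says that of the two realization maps
\[
[S^{2nj-1,nj},\LL_n]\longrightarrow\pi_{2nj-1}(\re\LL_n)\qquad\text{and}\qquad[S^{2nj,nj},\LL_n]\longrightarrow\pi_{2nj}(\re\LL_n),
\]
the first is injective and the second is surjective. The realization of $f_{j-1}\alpha_j$ is null, because $\re f_{j-1}$ extends over $\re J_j$. So $f_{j-1}\alpha_j$ is null, and $f_{j-1}$ has an extension $g:J_j\to\LL_n$. The maps $\re g$ and $h|_{\re J_j}$ are homotopic on $\re J_{j-1}$. They therefore differ by the action of an element of $\pi_{2nj}(\re\LL_n)$, via the coaction $J_j\to J_j\vee S^{2nj,nj}$. Lifting this element to $[S^{2nj,nj},\LL_n]$ and letting it act on $g$, we obtain a standard extension.
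\end{proof}

\begin{proposition}
\label{prop:shift}
If $n\geq2$ and $t\geq-1$, then $P(S^{2n+1,n+1},t)$ implies $P(S^{2n+1,n},t)$.
\end{proposition}

\begin{proof}
The hypothesis says that $S^{2n+1,n+1}$ satisfies $C(s,w)$ for $s\leq n+t$ and $s-w\geq-3$. Let $j\geq1$ be the largest integer with $nj-1\leq n+t$. By repeated application of Lemma~\ref{lem:standard}(2), there is a standard map $f_j$.

Suppose that $s\leq n+t$ and $s-w\geq-2$. Then $S^{2n+1,n+1}$ satisfies $C(s,w+1)$. By Proposition~\ref{prop:tateloops}(2), this means that $\LL_n$ satisfies $C(s,w)$. The choice of $j$ gives $s\leq n(j+1)-2$. By Lemma~\ref{lem:standard}(1), both maps
\[
\re\Omega^{w,w}J\longleftarrow\re\Omega^{w,w}J_j\longrightarrow\re\Omega^{w,w}\LL_n
\]
are then bijective on $\pi_s$ and surjective on $\pi_{s+1}$. Since $f_j$ is standard, they are compatible with the comparison maps to $\Omega^w\re J\simeq\Omega^w\re\LL_n$. It follows that $J$ satisfies $C(s,w)$. By Lemma~\ref{lem:permanence}(3), $S^{2n+1,n}$ satisfies $C(s+1,w)$. As $d(S^{2n+1,n})=n+1$ and $c(S^{2n+1,n})=1$, this is the assertion $P(S^{2n+1,n},t)$.
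\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
We prove $P(S,t)$ for all allowable spheres $S=S^{a,b}$ by induction on $t$. Suppose first that $s\leq d(S)-2$ and $s-w\geq c(S)-2$. The source of $\rho_{s,w}$ vanishes by connectivity. The target of $\rho_{s+1,w}$ vanishes because
\[
s+w+1\leq2s-c(S)+3\leq2d(S)-c(S)-1=a-1.
\]
This proves $P(S,-2)$.

Now let $t\geq-1$, and assume the assertion for $t-1$. Starting from $S$, form a sequence of allowable spheres by smashing with $S^1$ when $c\leq0$, and by replacing $S^{2n+1,n}$ with $S^{2n+1,n+1}$ when $c=1$. By Propositions~\ref{prop:desuspension} and~\ref{prop:shift}, the assertion $P(-,t)$ for any term of the sequence implies it for the preceding term. The sequence contains $S^{2N-1,N}$ for every $N>b$, so we conclude by Proposition~\ref{prop:stablerange}.
\end{proof}

\section{Applications}
We first complete the construction of the maps $f_j$. We then use the result, together with Theorem~\ref{thm:comparison}, to identify spaces of polynomial maps.

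\subsubsection*{An unstable periodicity in every weight}
\begin{theorem}
\label{thm:periodicity}
For every $n\geq1$, there is an equivalence $\Omega S^{2n+1,n}\simeq\Omega^{1,1}S^{2n+1,n+1}$.
\end{theorem}

\begin{proof}
The case $n=1$ is \cite[Theorem 6.7]{ABHWhitehead}. For $n\geq2$, Theorem~\ref{thm:comparison} and Lemma~\ref{lem:standard}(2) provide compatible standard maps $f_j$ for all $j$. Their colimit $J\to\LL_n$ induces isomorphisms on all homotopy sheaves by Lemma~\ref{lem:standard}(1).
\end{proof}

\subsubsection*{Realization of mapping spaces}
To pass from $\Omega^{w,w}$ to $\Omega^{2w-1,w}$ and $\Omega^{2w,w}$, we must take simplicial loops of spaces that need not be connected. This is the purpose of the second condition below.

\begin{defn}
A pointed connected motivic space $\Y$ with simply connected realization is \emph{admissible} if, for every $w\geq0$,
\begin{enumerate}[label=(\alph*)]
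\item $\Y$ satisfies $C(s,w)$ for all $s\geq w-2$, and
\item the sheaf $\bpi_i\Omega^{w,w}\Y$ is rigid for all $i<w$.
\end{enumerate}
\end{defn}

\begin{proposition}
\label{prop:admissible}
The quadrics $Q_m$ for $m\geq2$, and the groups $SL_r$ and $Sp_{2r}$, are admissible.
\end{proposition}

\begin{proof}
Condition (a) holds for $Q_m$ with $m\geq4$ by Theorem~\ref{thm:comparison}. The group $Q_3\cong SL_2$ is a retract of $\Omega\Sigma SL_2\simeq\Omega S^{4,2}$, so it satisfies (a) by Lemma~\ref{lem:permanence}(2) and (3).

Next, we check (b) for $m\geq3$. It holds for $w\leq1$ by connectedness. For $w\geq2$, it may be checked rationally by Lemma~\ref{lem:rigidity}. Set $\mathbf K_i^q=\bpi_i\Omega^{w,w}K(\Z(q),2q)\otimes\Q$. By Example~\ref{ex:EM}, this sheaf vanishes unless $w\leq q\leq i$. Thus, for $i\leq w$, it is either zero or the constant sheaf $\Q$, and so it is rigid. The same example gives $\bpi_i\Omega^{w,w}Q_{2n-1}\otimes\Q\cong\mathbf K^n_{i+1}$, which settles the case of odd $m$.

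For $n\geq2$, Wickelgren and Williams \cite[\S8]{WW} construct a $2$-local fiber sequence
\[
S^{2n,n}\longrightarrow\Omega S^{2n+1,n}\longrightarrow\Omega S^{4n+1,2n}.
\]
By Theorem~\ref{thm:periodicity} and Example~\ref{ex:EM}, the last two spaces are rationally equivalent to $K(\Z(n),2n)$ and $K(\Z(2n),4n)$. We obtain exact sequences $\mathbf K^{2n}_{i+1}\to\bpi_i\Omega^{w,w}Q_{2n}\otimes\Q\to\mathbf K^n_i$, whose outer terms are rigid for $i<w$. This settles the case of even $m\geq4$.

Finally, both conditions pass from the base and fiber of a fiber sequence to its total space. The space $B\Gm=K(\Z(1),2)$ is admissible by Lemma~\ref{lem:permanence}(5) and Example~\ref{ex:EM}. The remaining cases thus follow from the fiber sequences
\[
Q_3\to Q_2\to B\Gm,\qquad SL_{r-1}\to SL_r\to Q_{2r-1},\qquad Sp_{2r-2}\to Sp_{2r}\to Q_{4r-1}.\qedhere
\]
\end{proof}

By an \emph{even cell complex}, we mean a pointed motivic space obtained from a point by finitely many cell attachments along maps from spheres $S^{2w-1,w}$ with $w\geq1$. Examples are the quadrics $Q_{2n}$ and the projective spaces $\PP^n$. The smooth affine variety of idempotent $(n+1)\times(n+1)$ matrices of rank one is another, since it is an affine bundle over $\PP^n$.

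\begin{proposition}
\label{prop:mapping}
Let $\Y$ be admissible, and let $\X$ be either an even cell complex or a sphere $S^{2w-1,w}$ with $w\geq1$. Then the comparison map $\re\iMap(\X,\Y)\to\Map(\re\X,\re\Y)$ is an equivalence.
\end{proposition}

\begin{proof}
Evaluation at the base-point gives a fiber sequence $\iMap_*(\X,\Y)\to\iMap(\X,\Y)\to\Y$ with connected base. By Lemma~\ref{lem:fibers}(1), it suffices to treat pointed mapping spaces.

Suppose that $\X=S^{2w-1,w}$. By (b) and Lemma~\ref{lem:fibers}(2), we have $\re\Omega^{2w-1,w}\Y\simeq\Omega^{w-1}\re\Omega^{w,w}\Y$. By (a), $\rho_{s,w}$ is bijective for $s\geq w-1$. The comparison map is therefore bijective on $\pi_0$ and on the homotopy groups at the base-point. It is a map of connected spaces if $w=1$, and a loop map if $w\geq2$. In either case, it is an equivalence.

Now suppose that the result holds for $\X'$, and that $\X$ is the cofiber of a map $S^{2w-1,w}\to\X'$. There is a fiber sequence
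\[
\iMap_*(\X,\Y)\longrightarrow\iMap_*(\X',\Y)\longrightarrow\Omega^{2w-1,w}\Y.
\]
The sheaf of components of its base is $\bpi_{w-1}\Omega^{w,w}\Y$, which is rigid by (b). So $\re$ preserves this sequence. The comparison map is an equivalence for the base and the total space, hence also for the fiber.
\end{proof}

\subsubsection*{Spaces of polynomial maps}
\begin{theorem}
\label{thm:oka}
Let $X$ be either a quadric $Q_n$ with $n\geq1$, or a smooth affine variety that is motivically equivalent to an even cell complex. Let $Y$ be $Q_m$ with $m\geq2$, $SL_r$ or $Sp_{2r}$. Then the map
\[
\Pol(X,Y)\longrightarrow\Map(X(\C),Y(\C))
\]
is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Let $\mathscr H$ be the presheaf $U\mapsto\operatorname{Hom}(U\times X,Y)$ on $\Sm$. It is the union of the presheaves $h_{H_e}$, where $H_e$ is the affine scheme of morphisms $X\to Y$ of degree $\leq e$. By Lemma~\ref{lem:singular}, $\re\mathscr H$ is the homotopy colimit of the spaces $H_e(\C)$. The transition maps are closed embeddings, so $\re\mathscr H\simeq\Pol(X,Y)$.

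Asok, Hoyois and Wendt \cite[\S\S2.3, 3.3 and 4.2]{AHW} proved that each of the varieties $Y$ is $\A^1$-naive. This means that, for every smooth affine $V$, the map from the simplicial set $\operatorname{Hom}(V\times\Delta^\bullet,Y)$ to $(\Lmot Y)(V)$ is an equivalence, where $\Delta^\bullet$ denotes the algebraic simplices. Taking $V=U\times X$ with $U$ affine, we see that $\mathscr H\to\iMap(X,\Lmot Y)$ is a motivic equivalence. Hence $\Pol(X,Y)\simeq\re\iMap(X,\Lmot Y)$.

Under this equivalence, the map in the statement is the comparison map, since both are adjoint to the realization of the evaluation $\mathscr H\times X\to Y$. The theorem now follows from Propositions~\ref{prop:admissible} and~\ref{prop:mapping}.
\end{proof}

\begin{theorem}
\label{thm:spheres}
For all $m,n\geq1$, the map $\Pol(Q_n,Q_m)\to\Map(Q_n(\C),Q_m(\C))$ is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
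After Theorem~\ref{thm:oka}, only the case $m=1$ remains. The space $\Pol(Q_n,\Gm)$ is the group of units of $\mathscr O(Q_n)$. This is $\C^\times\times t^{\Z}$ if $n=1$ and $\C^\times$ if $n\geq2$, and the assertion is clear in both cases.
\end{proof}

\begin{cor}
\label{cor:groups}
For all $n,r\geq1$, there are weak equivalences $SL_r(\mathscr O(Q_n))\simeq\Map(S^n,SU(r))$ and $Sp_{2r}(\mathscr O(Q_n))\simeq\Map(S^n,Sp(r))$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:oka}, and retract each complex group onto a maximal compact subgroup.
\end{proof}

\begin{rem}
Some restriction on the source in Theorem~\ref{thm:oka} is necessary. The group $H^2(Q_2(\C),\Z)$ is generated by the Chern class of an algebraic line bundle, while $Q_1\times Q_1$ has trivial Picard group. Every polynomial map $Q_1\times Q_1\to Q_2$ therefore has degree zero. In this case, the map in Theorem~\ref{thm:oka} is not surjective on path components.
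\end{rem}

\end{document}
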